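\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Residual finiteness and integral structures]{Residual finiteness and the Breuil-Schneider conjecture for $GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\mathbb{Q}_p$. Assaf, Kazhdan and de Shalit proved the Breuil-Schneider conjecture for the locally algebraic principal series of $GL_2(F)$ which are unramified of low weight, or tamely ramified and smooth up to a twist. We give a short proof which treats both cases at once, and needs no restriction on the weight or on the ramification.
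\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

Let $F$ be a finite extension of $\mathbb{Q}_p$, with ring of integers $\OO$, uniformizer $\pi$ and residue field of order $q$. Fix an algebraic closure $E$ of $F$, and let $C$ be its completion. All norms and seminorms below are ultrametric.

Consider a representation $\rho=\tau\otimes\sigma$ of $G=GL_2(F)$ over $E$, with $\tau$ algebraic and $\sigma$ smooth. By a theorem of Prasad ([P01], Theorem 1), $\rho$ is irreducible whenever both factors are. One asks whether its space $V_\rho$ has an \emph{integral structure}, that is, a $G$-stable $\OO_E$-submodule which generates it as a vector space and contains no line. The unit ball of a $G$-invariant norm is such a submodule.

Breuil and Schneider [Br-Sch07] conjectured the answer, for general linear groups of any rank. Their conditions are necessary, by Hu [Hu09]. They are sufficient when $\sigma$ is essentially square integrable, by Sorensen [So13]. For $GL_2$ the difficulty therefore lies in the principal series.

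\subsection{The main result}

Let $\chi_1,\chi_2:F^\times\to E^\times$ be smooth characters, and $B$ the upper triangular subgroup of $G$. We write $\sigma=Ind_B^G(\chi_1,\chi_2)$ for the representation by right translation on the locally constant functions $\varphi:G\to E$ satisfying
\begin{equation}
\varphi\left(\mat{a}{b}{0}{d}g\right)=\chi_1(a)\chi_2(d)\varphi(g).
\end{equation}
Let $\tau=\det^m\otimes Sym^n$, where $m\in\mathbb{Z}$ and $n\ge0$, and put
\begin{equation}
\alpha=q\chi_1(\pi)\pi^{m+n},\qquad \beta=\chi_2(\pi)\pi^{m+n}.
\end{equation}
The conditions of Breuil and Schneider for $\rho=\tau\otimes\sigma$ read
\begin{equation}\label{BS}
\text{(i) }\ |\chi_1(\pi)\chi_2(\pi)\pi^{2m+n}|=1,\qquad\text{(ii) }\ |\alpha|\le1,\ \ |\beta|\le1.
\end{equation}
The first says that the center acts by scalars of absolute value $1$. These are the conditions (1.7) of [A-K-dS13], in whose notation $\alpha=q\pi^n\tilde\lambda$ and $\beta=q\pi^n\tilde\mu$.

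\begin{theorem}\label{main}
If $\sigma$ is irreducible and (i) and (ii) hold, then $\rho$ has a $G$-invariant norm, and hence an integral structure.
\end{theorem}

The main theorem of Assaf, Kazhdan and de Shalit ([A-K-dS13], Theorem 1.1) gives the integral structure under one of two further hypotheses: (1) the $\chi_i$ are unramified and $n<q$, or (2) the $\chi_i$ are tamely ramified and $n=0$. Their proof, which builds on [K-dS12], estimates Fourier coefficients in the Kirillov model. Case (1) goes back to Breuil [Br03] and de Ieso [dI13], who compute with the spherical Hecke operator on the tree. Assaf [A21] extended that method to some larger weights. Case (2) goes back to Vign\'eras [V08], who uses coefficient systems. Her proof was simplified by Hu [Hu21]; see also [N-Sh23]. Beyond these ranges, integral structures have been obtained from $(\phi,\Gamma)$-modules when $F=\mathbb{Q}_p$ [B-B10], and in many cases from global patching [CEGGPS16]. To our knowledge, Theorem \ref{main} is new in the generality stated.

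\subsection{An outline of the proof}

We realize $V=V_\rho\otimes_EC$ as a space of functions on the projective line. To each ball $U\subset\mathbb{P}^1(F)$ we attach a finite dimensional space $V_U$ of functions supported on $U$. Cutting a ball into its $q$ maximal sub-balls defines an operator $S$ on $X=\bigoplus_UV_U$, and
\begin{equation}\label{pres}
V\simeq X/(1-S)X
\end{equation}
as representations of $G$ (Lemma \ref{presentation}). Condition (i) provides $X$ with a $G$-invariant norm. We shall prove the following statement, in which $\sigma$ is allowed to be reducible.

\begin{theorem}\label{notdense}
If (i) and (ii) hold, then $(1-S)X$ is not dense in $X$.
\end{theorem}

\begin{proposition}
Theorem \ref{main} follows from Theorem \ref{notdense}.
\end{proposition}

\begin{proof}
The quotient seminorm on $V$ given by \eqref{pres} is $G$-invariant, and is non-zero by Theorem \ref{notdense}. It remains non-zero on $V_\rho$, which spans $V$. Its kernel in $V_\rho$ is thus a proper subrepresentation, and vanishes because $\rho$ is irreducible.
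\end{proof}

Theorem \ref{notdense} rests on two observations. First, $X$ is free of finite rank over the group ring of a residually finite group, so $1-S$ behaves like a square matrix: if its image is dense, it is \emph{bijective} on the completion $\widehat X$. Second, a unique solution of $y-Sy=x$ inherits the symmetries of $x$. We take for $x$ the characteristic function of $\OO$, and check that no solution in $\widehat X$ is invariant under translation by $\OO$. Each of the two inequalities in (ii) is used once in this check.

The earlier local proofs have to control specific lattices, and do so by separate arguments in cases (1) and (2). Here no lattice is computed, and there is no need for Fourier analysis, Gauss sums, Hecke algebras or reduction modulo $p$. The price is that the proof is not effective. In particular, we neither use nor recover the bound on Fourier coefficients ([A-K-dS13], Theorem 1.2) from which that paper deduces its main theorem.

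Several ingredients have a history. The presentation \eqref{pres} is an elementary relative of those in [Sch-St97] and [Br03]. Lemma \ref{finite} is a Banach space version of the stable finiteness of group rings of residually finite groups (see [E-Sz04] for a more general result), and its proof follows the classical argument that such groups are surjunctive [G73]. Discrete groups acting on the tree, as in Corollary \ref{bijective}, go back to Ihara [I66]. Lemma \ref{infinity} is a form of the familiar fact that Haar measure is $p$-adically unbounded. The earlier proof closest in spirit is that of Hu [Hu21], who also assumes that no integral structure exists and then counts dimensions, in his case in a diagram modulo $p$.

\section{Preliminary results}

From now on we assume (i). A \emph{polynomial} always has coefficients in $C$ and degree at most $n$.

\subsection{A model on the projective line}

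Let $g=\smat{a}{b}{c}{d}$ act on $\mathbb{P}^1(F)$ by $gz=(az+b)/(cz+d)$, and realize $\tau$ on polynomials by $(gP)(z)=(\det g)^m(a-cz)^nP(g^{-1}z)$. Put $\theta=\chi_2/\chi_1$. The matrices $w_z=\smat{0}{-1}{1}{-z}$ satisfy
\[
w_z=\mat{-z^{-1}}{-1}{0}{-z}\mat{1}{0}{-z^{-1}}{1},\qquad
w_zg=\mat{\frac{\det g}{a-cz}}{-c}{0}{a-cz}w_{g^{-1}z}.
\]
Sending $P\otimes\varphi$ to the function $P(z)\varphi(w_z)$ therefore gives the usual model of $V$. It consists of the locally polynomial functions $f:F\to C$ for which there is a polynomial $f^\infty$ with
\[
f(z)=\theta(z)f^\infty(z)\qquad(|z|\gg0).
\]
The action, extended by continuity where $a-cz=0$, is
\begin{equation}\label{action}
(gf)(z)=\chi_1(\det g)(\det g)^m\,\theta(a-cz)(a-cz)^n\,f(g^{-1}z).
\end{equation}
For $k\in\mathbb{Z}$ and $b\in F$ let $t_{k,b}=\smat{\pi^k}{b}{0}{1}$. Since $\theta$ is smooth and $\theta(\pi)=q\beta/\alpha$,
\begin{equation}\label{affine}
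(t_{k,b}^{-1}f)(z)=\beta^{-k}f(b+\pi^kz),\qquad
(t_{k,b}^{-1}f)^\infty(z)=(q/\alpha)^kf^\infty(b+\pi^kz).
\end{equation}
For $\Pi=\smat{0}{1}{\pi}{0}$ we have
\begin{equation}\label{flip}
(\Pi f)(z)=\text{const}\cdot\theta(z)z^nf\left(\frac1{\pi z}\right).
\end{equation}

\subsection{Balls and their subdivision}

A \emph{disk} is a set $D=b+\pi^k\OO=t_{k,b}\OO$. We write $D^+=b+\pi^{k-1}\OO$ and $D^c=\mathbb{P}^1(F)-D$. A \emph{ball} is a disk or the complement of a disk. Note that $\Pi\OO=\OO^c$, so $G$ permutes the balls transitively. They correspond to the oriented edges of the $(q+1)$-regular tree of $G$, and passing to the complement reverses the edge (see [Se80], II.1, for the tree). The stabilizer of $\OO$ is $F^\times I$, where $I$ is the group of matrices in $GL_2(\OO)$ with $c\in\pi\OO$.

Each ball is the disjoint union of its $q$ maximal proper sub-balls, which we call its \emph{children}. The children of $D=b+\pi^k\OO$ are the cosets of $\pi^{k+1}\OO$ in it. The children of $D^c$ are $(D^+)^c$ and the $q-1$ children of $D^+$ other than $D$.

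Fix $e\ge1$ such that $\theta$ is trivial on $1+\pi^e\OO$. Let $V_\OO$ be the finite dimensional space of functions which vanish off $\OO$ and are polynomial on each coset of $\pi^e\OO$. Give it the sup norm. An element of $I$ permutes the cosets of $\pi^e\OO$ in $\OO$, and on each of them $a-cz$ is a unit and $\theta(a-cz)$ is constant. By \eqref{action} and (i), $F^\times I$ preserves $V_\OO$ and its norm. For a ball $U=g\OO$ we may thus define
\[
V_U=gV_\OO,\qquad \|f\|_U=\|g^{-1}f\|_\OO .
\]
The functions in $V_U$ vanish off $U$. We write $1_U$ for the characteristic function of $U$.

\begin{lemma}\label{local}
Let $D=b+\pi^k\OO$.

(a) Every $f\in V_D$ is polynomial on each coset of $\pi^{k+e}\OO$.

(b) If $f\in V_{D^c}$ and $f^\infty=0$, then $f$ vanishes off $b+\pi^{k-e}\OO$.

(c) If $U'$ is a child of a ball $U$, then $1_{U'}V_U\subset V_{U'}$.
\end{lemma}

\begin{proof}
Using the action of $G$ we may assume that $D=U=\OO$. Then (a) holds by definition, and (c) follows from \eqref{affine}. In (b), $\Pi^{-1}f\in V_\OO$ vanishes near $0$, hence on $\pi^e\OO$. So $f$ vanishes on $\Pi(\pi^e\OO)=(\pi^{-e}\OO)^c$.
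\end{proof}

Let $X=\bigoplus_UV_U$ be the external direct sum over all balls, normed by $\|x\|=\max_U\|x_U\|_U$. Write $[U,f]$ for $f\in V_U$ placed in the summand $U$. The group $G$ acts isometrically on $X$ by $g[U,f]=[gU,gf]$. We define $G$-equivariant maps $S:X\to X$ and $\Sigma:X\to V$ by
\begin{equation}
S[U,f]=\sum_{U'\text{ child of }U}[U',1_{U'}f],\qquad \Sigma[U,f]=f.
\end{equation}

\begin{lemma}\label{presentation}
The map $\Sigma$ is surjective, and its kernel is $(1-S)X$.
\end{lemma}

\begin{proof}
For $r\ge0$, partition $\mathbb{P}^1(F)$ into $(\pi^{-r}\OO)^c$ and the cosets of $\pi^r\OO$ in $\pi^{-r}\OO$. Let $X_r$ be the sum of the corresponding summands of $X$. These balls are disjoint, so $\Sigma$ is injective on $X_r$. Given $f\in V$ and $r$ large, $f$ is polynomial on each disk of the partition and equals $\theta f^\infty$ on the remaining ball. Thus $f\in\Sigma X_r$, by \eqref{affine} and \eqref{flip}.

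Clearly $\Sigma(1-S)=0$. It remains to see that each $x\in X$ is congruent modulo $(1-S)X$ to an element of some $X_r$. Take $r$ so large that every disk $D$ with $x_D\ne0$ or $x_{D^c}\neq0$ is a union of cosets of $\pi^r\OO$ in $\pi^{-r}\OO$. We may replace any term $[U,f]$ of $x$ by $S[U,f]$. This trades $D^c$ for $(D^+)^c$ and some disks, and we repeat it until $(\pi^{-r}\OO)^c$ is reached. We then subdivide all the disks down to cosets of $\pi^r\OO$.
\end{proof}

\subsection{Passing from dense image to bijectivity}

A group is \emph{residually finite} if each of its finite subsets injects into some finite quotient.

\begin{lemma}\label{finite}
Let $\Gamma$ be a residually finite group, and $W$ a finite dimensional normed space over $C$. Give $Y=C[\Gamma]\otimes W$ the norm $\|\sum\gamma\otimes w_\gamma\|=\max\|w_\gamma\|$. Then every $C[\Gamma]$-endomorphism $A$ of $Y$ is bounded. If $A$ has dense image, it is bijective on the completion $\widehat Y$.
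\end{lemma}

\begin{proof}
Every linear map $W\to Y$ extends uniquely to a $C[\Gamma]$-endomorphism of $Y$. By the ultrametric inequality the extension has the same operator norm, which is finite. Suppose that $AY$ is dense. Approximating a basis of $W$ by elements of $AY$, we find a $C[\Gamma]$-endomorphism $R$ with
\[
\|1-AR\|<1.
\]
Then $AR$ is invertible on $\widehat Y$, so $A$ is surjective there.

Given $v\in Y$, choose a finite quotient $\bar\Gamma$ into which the support of $v$ injects. Let $\bar Y=C[\bar\Gamma]\otimes W$, normed in the same way. The projection $Y\to\bar Y$ does not increase norms, and $\|\bar v\|=\|v\|$. Every $C[\Gamma]$-endomorphism of $Y$ descends to $\bar Y$, with no increase in its norm. Hence $\|1-\bar A\bar R\|<1$, and $\bar A\bar R$ is an isometry. In particular $\bar R$ is injective. \emph{As $\bar Y$ is finite dimensional, $\bar R$ is surjective.} Writing $\bar v=\bar Ru$, we get
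\[
\|v\|=\|\bar Ru\|\le\|R\|\,\|u\|=\|R\|\,\|\bar A\bar v\|\le\|R\|\,\|Av\|.
\]
The inequality $\|v\|\le\|R\|\,\|Av\|$ extends by continuity to $\widehat Y$, so $A$ is injective there.
\end{proof}

\begin{corollary}\label{bijective}
The operator $1-S$ is bounded. If $(1-S)X$ is dense in $X$, then $1-S$ is bijective on $\widehat X$.
\end{corollary}

\begin{proof}
Let $\Gamma=\langle s_0,\dots,s_q\mid s_i^2=1\rangle$. This group is residually finite. Indeed, let $s_i$ act on the finite set $\Gamma_r$ of elements of length at most $r$, sending $\gamma$ to $s_i\gamma$ if the latter lies in $\Gamma_r$, and fixing $\gamma$ otherwise. This defines an action of $\Gamma$ in which each $\gamma\in\Gamma_r$ sends $1$ to $\gamma$. So $\Gamma_r$ injects into a finite quotient.

Fix a vertex $o$ of the tree. Since $\Pi$ reverses an edge, the $q+1$ edges at $o$ are reversed by conjugates $g_0,\dots,g_q$ of $\Pi$. Each $g_i^2$ is the scalar matrix $\pi$. By (i), this matrix acts on $X$ by $\kappa^2$ for some $\kappa\in C$ with $|\kappa|=1$. We let $s_i$ act on the tree by $g_i$, and on $X$ by $\kappa^{-1}g_i$. The resulting action of $\Gamma$ on $X$ is isometric, commutes with $S$, and permutes the summands as it permutes the oriented edges.

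The neighbors of $\gamma o$ are the $q+1$ vertices $\gamma s_io$. Every path from $o$ is thus uniquely of the form $o,\ s_{i_1}o,\ s_{i_1}s_{i_2}o,\dots$, and it backtracks exactly when two consecutive indices agree. So reduced words correspond bijectively to vertices, and $\Gamma$ acts simply transitively on the vertices. It follows that $X=C[\Gamma]\otimes W$ isometrically, where $W$ is the sum of the summands indexed by the edges leaving $o$. Now apply Lemma \ref{finite}.
\end{proof}

\section{The equation $y-Sy=x$}

\subsection{The recursion relations}

Assume (i) and (ii), and suppose that $(1-S)X$ is dense in $X$. Let $x=[\OO,1_\OO]$. By Corollary \ref{bijective} there is a unique $y\in\widehat X$ with $y-Sy=x$. It is a family of functions $y_U\in V_U$, with $\|y_U\|_U\to0$, such that
\begin{equation}\label{rec}
y_U=x_U+1_U\sum_{U^*}y_{U^*},
\end{equation}
where $U^*$ runs over the balls having $U$ as a child.

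The translations $t_{0,b}$ with $b\in\OO$ fix $x$ and commute with $S$. By uniqueness they fix $y$, that is,
\begin{equation}\label{inv}
y_{U+b}(z+b)=y_U(z)\qquad(b\in\OO).
\end{equation}

For a disk $D$, the balls having $D^c$ as a child are the complements of the children of $D$. Iterating \eqref{rec}, we get for $D=b+\pi^k\OO$ and any $l\ge k$
\begin{equation}\label{up}
y_{D^c}=1_{D^c}\sum_{D'}y_{(D')^c},
\end{equation}
where $D'$ runs over the cosets of $\pi^l\OO$ in $D$.

\begin{lemma}\label{infinity}
For every disk $D$ we have $y_{D^c}=0$.
\end{lemma}

\begin{proof}
Put $P_D=(y_{D^c})^\infty$. By \eqref{up}, $P_D=\sum_{D'}P_{D'}$.

Let $D=b+\pi^k\OO$, with $b\in F$ and $k\ge0$. By \eqref{inv} the polynomial $P_D$ is invariant under translation by $\pi^k\OO$, so it is a constant. By \eqref{inv} again, this constant is the same for all $q^k$ cosets of $\pi^k\OO$ in $b+\OO$. Hence $P_D=q^{-k}P_{b+\OO}$, and \eqref{affine} gives
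\[
(t_{k,b}^{-1}y_{D^c})^\infty=\alpha^{-k}P_{b+\OO}.
\]
Fix $b$ and let $k\to\infty$. As $\|y_{D^c}\|_{D^c}\to0$, the functions $t_{k,b}^{-1}y_{D^c}$ tend to $0$ in the finite dimensional space $V_{\OO^c}$. The left hand side therefore tends to $0$. Since $|\alpha|\le1$, we conclude that $P_{b+\OO}=0$.

Thus $P_D=0$ when $k\ge0$, and by additivity for every disk $D$. Now take $l=k+e$ in \eqref{up}. By Lemma \ref{local}(b) each $y_{(D')^c}$ vanishes off $D$, so $y_{D^c}=0$.
\end{proof}

\subsection{Conclusion of the proof}

The only disk having the disk $D$ as a child is $D^+$. By Lemma \ref{infinity}, the relation \eqref{rec} becomes
\begin{equation}
y_D=x_D+1_Dy_{D^+}.
\end{equation}
Fix $b\in F$, and let $a_k$ be the value of $y_{b+\pi^k\OO}$ at $b$. Then $a_k=a_{k-1}$ for $k\neq0$, while $a_0=a_{-1}+1_\OO(b)$. For $k\ge0$, \eqref{affine} gives
\[
(t_{k,b}^{-1}y_{b+\pi^k\OO})(0)=\beta^{-k}a_0.
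\]
The functions $t_{k,b}^{-1}y_{b+\pi^k\OO}$ tend to $0$ in $V_\OO$ as $k\to\infty$. Since $|\beta|\le1$, we get $a_0=0$, and so $a_k=-1_\OO(b)$ for all $k<0$.

Taking $k=-e-1$ and letting $b$ run over $\pi^{-e-1}\OO$, we find that
\[
y_{\pi^{-e-1}\OO}=-1_\OO .
\]
By Lemma \ref{local}(a) the left hand side is a polynomial on $\pi^{-1}\OO$. The right hand side is not. This contradiction proves Theorem \ref{notdense}, and with it Theorem \ref{main}. \qed

\begin{remark}
Breuil and Schneider allow more generally $\tau=\bigotimes_\iota(\det^{m_\iota}\otimes Sym^{n_\iota})^\iota$, where $\iota$ runs over the $\mathbb{Q}_p$-embeddings of $F$ in $E$. The proof covers this case after a change of notation. For $u\in F$, read $u^m$ and $u^n$ as $\prod\iota(u)^{m_\iota}$ and $\prod\iota(u)^{n_\iota}$ throughout, including in $\alpha$, $\beta$ and \eqref{BS}. Take as polynomials the linear combinations of the functions $\prod\iota(z)^{j_\iota}$ with $0\le j_\iota\le n_\iota$. Apart from their realizing $\tau$, we used only that polynomials include the constants and are determined by their restriction to any non-empty open set. Both facts remain true.
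\end{remark}

\end{document}
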